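\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\arcosh}{\operatorname{arcosh}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\kasten}{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
{\Large\bf Willmore surfaces below $8\pi$\\[3mm]
which are not conformally minimal}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the energy bound $8\pi$ does not force a closed Willmore surface
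in $\Sp^3$ to be conformally minimal. Counterexamples exist in every
sufficiently large genus. They arise by reflection from surfaces of genus zero
with free boundary on a plane.
\end{abstract}

\section{Introduction}

Let $f:\Sigma\to\R^3$ be an immersion of a closed oriented surface, with
induced metric $g$, unit normal $\nu$ and second fundamental form $h$. We write
$H$ for the trace and $h^\circ$ for the tracefree part of $h$. The Willmore
energy is
\begin{equation}\label{eqenergy}
\cW(f)=\frac14\int_\Sigma H^2\,d\mu_g
=\frac12\int_\Sigma|h^\circ|^2\,d\mu_g+2\pi\chi(\Sigma).
\end{equation}
The measure $|h^\circ|^2d\mu_g$ is conformally invariant. We may therefore
also take $\Sp^3$ as ambient space, where $\cW(f)=\int(1+\frac14H^2)\,d\mu_g$.
In either space the critical points, called Willmore surfaces, are the
solutions of
\begin{equation}\label{eqwillmore}
W(f):=\Delta_gH+|h^\circ|^2H=0.
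\end{equation}
Minimal surfaces in $\Sp^3$, $\R^3$ or ${\mathbb H}^3$ solve
(\ref{eqwillmore}), and so do their M\"obius images. Such surfaces are called
{\em conformally minimal}.

Closed surfaces with $\cW<8\pi$ are embedded \cite{LY82}. In each genus the
infimum of $\cW$ is less than $8\pi$ and is attained \cite{Kus89,Sim93,BK03}.
Our question is whether (\ref{eqwillmore}) is rigid in this range:
\begin{center}
{\em Is every closed Willmore surface with $\cW<8\pi$ conformally minimal?}
\end{center}
This is true for spheres \cite{Bry84} and for the minimizing torus
\cite{MN14}. Kusner's conjecture \cite{Kus89} predicts it for the minimizer in
every genus, see \cite{KLW24} for a proof under symmetry assumptions. A
positive answer would reduce that conjecture to a problem about minimal
surfaces. As far as we know, all Willmore surfaces below $8\pi$ in the
literature are M\"obius images of minimal surfaces in $\Sp^3$, for instance
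those of \cite{Law70,Kap17,KKMS24}. If no energy bound is imposed, then
Pinkall's Hopf tori \cite{Pin85} are counterexamples. The survey \cite{LMR25}
lists the understanding of closed Willmore surfaces which are not conformally
minimal as one of the major problems of the subject. We prove that the answer
to the question is negative.

\medskip
{\bf Theorem } {\em For every sufficiently large integer $N$ there is a closed
embedded Willmore surface $\Sigma_N\subset\Sp^3$ of genus $N-1$ with
$$
\cW(\Sigma_N)=8\pi-e^{-N/2+o(N)}<8\pi,
$$
such that no open subset of $\Sigma_N$ is conformally minimal.}
\medskip

Our surfaces are related to the reflection principle of Kuwert and Lamm \cite{KL21}.
A surface which meets a plane orthogonally, and is critical under this
constraint, doubles to a Willmore surface, because even variations are
admissible and odd variations do not contribute. They observe that for a disk
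the double is conformally minimal by Bryant's theorem. We take instead a sphere
with $N$ small holes. Its double consists of two almost coincident spheres
joined by $N$ catenoidal necks. On this closed surface, symmetry reduces the
problem to even variations. We
also use the first variation formula with boundary terms as stated in
\cite[Section 1]{KL21}. For a compact surface $\Omega$ in $\R^3$ with outer
conormal $\eta$, and $\varphi=\langle f,\nu\rangle$, this formula and the
scale invariance of $\cW$ give
\begin{equation}\label{eqnoether}
\int_\Omega W(f)\varphi\,d\mu_g=\int_{\partial\Omega}
\Big(\varphi\,\partial_\eta H-H\,\partial_\eta\varphi
-\frac12H^2\langle f,\eta\rangle\Big)\,ds_g.
\end{equation}

The outline of the gluing follows Kapouleas' linearized doubling for minimal
surfaces \cite{Kap17,KM23}. One solves the linearized equation with
logarithmic poles, matches the poles to catenoids, solves the nonlinear
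equation modulo a finite dimensional space, and removes that space by
balancing. Formula (\ref{eqapproxenergy}) below corresponds to the area
expansion in \cite{KM23}. Biharmonic functions were used for Willmore
comparison surfaces in \cite{BK03}, and two spheres joined by catenoids are the
limit configuration at energy $8\pi$ in \cite{SSW26}. The new point is that for
the fourth order equation each neck may be a catenoid in its own M\"obius
chart. This leads to a balanced configuration with no minimal counterpart. It
consists of two staggered rows of necks, at a distance of order $(\log N)/N$
from each other.

Our bound for $N$ is not explicit, and the question remains open in low genus,
in particular for tori. The $\Sigma_N$ are not minimizers, since the energy of
Lawson's surfaces is below $8\pi$ by an amount of order $1/N$ \cite{HHT23}.

\section{Balancing of the necks}\label{secbalance}

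On $\Sp^2=\Sp^3\cap\{x_4=0\}$ we use the coordinate $z=e^{t+i\theta}$, where
$x_1+ix_2=e^{i\theta}/\cosh t$ and $x_3=\tanh t$. A {\em flat chart} is a
M\"obius function of $z$, extended to a M\"obius map
$\Sp^3\to(\C\times\R)\cup\{\infty\}$ which takes $\{x_4>0\}$ to the upper
halfspace. A {\em height} is a normal vector field along $\Sp^2$. Given a
conformal metric it is represented by a function, which is multiplied by
$e^\omega$ when the metric is multiplied by $e^{2\omega}$. We use the round
metric, flat charts, and the cylinder $dt^2+d\theta^2$. The linearized Willmore
equation for a height $u$ is $\Delta(\Delta+2)u=0$ in the round metric and
$\Delta^2u=0$ in every flat chart.

Let ${\mathcal S}$ be the space of heights spanned in the chart $z$ by
$1,{\rm Re\,}z,{\rm Im\,}z,|z|^2$. It has the same description in every flat
chart, and on the cylinder it is spanned by
$\cosh t,\sinh t,\cos\theta,\sin\theta$. For $\ell\in{\mathcal S}$ the
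function $\ell\log|z-p|$ is biharmonic on $\C\setminus\{p\}$, and
$$
\langle\ell,\ell\rangle:=|\nabla\ell|^2-\ell\Delta\ell
$$
is a constant, the same in all flat charts and on the cylinder.

Write $N=2m$ or $N=2m+1$. Our parameters
$\xi=(\lambda,y,\alpha,\beta,\gamma,\kappa,\sigma,c,d)$ range over a small
fixed closed ball $B$ around
$$
\xi_0=\big(\tfrac12,\tfrac14,0,1,1,\tfrac32,0,\tfrac32,\tfrac12\big),
$$
where $c,d$ are omitted for even $N$. We define $\eps$ and $T$ by
\begin{equation}\label{eqscales}
\eps=e^{-\lambda m},\qquad e^{-2mT}=\frac ym.
\end{equation}
The set $P$ of neck positions consists of the two rows
$$
P_+=\{t=T,\ \theta\in\tfrac{2\pi}m{\mathbb Z}\},\qquad
P_-=\{t=-T,\ \theta\in\tfrac\pi m+\tfrac{2\pi}m{\mathbb Z}\},
$$
and for odd $N$ also of the pole $o=\{z=0\}$. Put $\gamma_+=1$,
$\gamma_-=\gamma$ and
$$
a_o=ce^{-t}-de^t,\qquad a_+=\alpha\cosh t+\beta\sinh t,\qquad
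a_-=-a_+-\frac{a_o}m,
$$
with $a_o=0$ for even $N$. On the cylinder we define $\ell_o=\eps a_o$,
$G_o=t/2$, and for $p=(t_p,\theta_p)\in P_\pm$
$$
\ell_p=\eps\big(a_\pm+\gamma_\pm\cos(\theta-\theta_p)\big),\qquad
G_p=\tfrac12\log\big(2\cosh(t-t_p)-2\cos(\theta-\theta_p)\big).
$$
Let $u$ be the height which on the cylinder is represented by
\begin{equation}\label{eqv}
v=m\eps(\kappa\cosh t+\sigma\sinh t)+\sum_{p\in P}\ell_pG_p.
\end{equation}
We have $\sum_p\ell_p=0$, and $G_p-\log|z-p|+t/2$ is constant. Hence
$u-\sum_p\ell_p\log|z-p|$ belongs to ${\mathcal S}$, and $u$ is smooth and
biharmonic on $\Sp^2\setminus P$, including $z=\infty$. It is invariant under
the reflections at the meridians $\theta\in\frac\pi m{\mathbb Z}$.

In the chart $z$ let $\tau_p=\ell_p(p)$, which is positive and comparable to
$\eps$. Near $p$ we define the smooth height
\begin{equation}\label{eqR}
R_p=u-\frac12\,\ell_p\log\frac{4|z-p|^2}{\ell_p(p)\,\ell_p}.
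\end{equation}
The argument of the logarithm is given by the same formula in every flat
chart. For $p\in P_\pm$ this also holds on the cylinder, with $|z-p|^2$
replaced by $e^{2G_p}$. We call $\xi$ {\em matched} if $R_p(p)=0$ and
$dR_p(p)=0$ for all $p\in P$. Further we put
\begin{equation}\label{eqFp}
\cF_p=2\pi\Big(\frac32\langle\ell_p,\ell_p\rangle-\ell_p(p)\,\Delta R_p(p)\Big),
\end{equation}
evaluated on the cylinder for $p\in P_\pm$ and in the chart $z$ for $p=o$. If
$\xi$ is matched, then any flat chart gives the same value.

Consider a graph over a neighborhood of the circle $\{|w|=r\}$ in a flat chart
$w$. The quadratic part of the boundary integral in (\ref{eqnoether}) is
\begin{equation}\label{eqflux}
\cF(u)=\int_{|w|=r}\Big(\varphi\,\partial_r\Delta u-\Delta u\,\partial_r\varphi
-\frac r2(\Delta u)^2\Big)\,ds,\qquad\varphi=u-r\partial_ru.
\end{equation}
The integrand is the normal component of a vector field with divergence
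$\varphi\Delta^2u$. Thus $\cF(u)$ does not depend on $r$ as long as $u$ is
biharmonic. We denote by $\cF_0$ its value on the circle $\{|z|=1\}$ in the
chart $z$.

\begin{lemma}\label{lemmalocal}
Let $\xi$ be matched, $p\in P$ and $\tau=\tau_p$. In the chart
$$
w=w_p=\frac{z-p}{1-b(z-p)},\qquad b=-\frac{\partial_z\ell_p(p)}\tau,
$$
we have, with $r=|w|$ and $4k\tau=\langle\ell_p,\ell_p\rangle$,
\begin{equation}\label{eqexpansion}
u=(\tau-kr^2)\log\frac{2r}\tau+\tilde R,
\end{equation}
where $\tilde R$ is smooth and $\tilde R(0)=0$, $d\tilde R(0)=0$. Moreover
$\cF(u)=\cF_p$ on small circles, and
\begin{equation}\label{eqJ}
J(r):=\int_{|w|=r}(u\,\partial_r\Delta u-\Delta u\,\partial_ru)\,ds\ \to\
\cF_p-2\pi\langle\ell_p,\ell_p\rangle\quad\mbox{as }r\to0.
\end{equation}
\end{lemma}

{\em Proof. }Passing to the chart $w$ multiplies $\ell_p$ by
$|1-b(z-p)|^{-2}$. By the choice of $b$ this gives $\ell_p=\tau-kr^2$. From
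(\ref{eqR}) we get (\ref{eqexpansion}) with
$$
\tilde R=R_p-\tfrac12\ell_p\log(\ell_p/\tau)=R_p+\tfrac k2r^2+O(r^4).
$$
Put $4q=\Delta\tilde R(0)$, so that $\cF_p=8\pi\tau(2k-q)$. With
$s=\log(2r/\tau)$ we have
$$
u=\tau s+O(r^2\log r),\quad\varphi=\tau(s-1)+O(r^2\log r),\quad
\Delta u=4q-4k(s+1)+O(r),
$$
and these expansions may be differentiated. Letting $r\to0$ we obtain
$\cF(u)=8\pi\tau(2k-q)$ and $J(r)\to8\pi\tau(k-q)$. \kasten

Now fix points $p_\pm\in P_\pm$, and let $\Phi_m(\xi)$ be the vector with
components
$$
\frac{R_{p_\pm}(p_\pm)}{m\eps},\quad\frac{\partial_tR_{p_\pm}(p_\pm)}{m\eps},
\quad\frac{\cF_{p_\pm}}{2\pi m\eps^2},\quad\frac{\cF_0}{4\pi m^2\eps^2},\quad
\frac{R_o(o)}{m\eps},\quad\frac{\cF_o}{2\pi m\eps^2}.
$$
The last two are omitted for even $N$, so that $\Phi_m$ and $\xi$ have equally
many components. By symmetry, $\xi$ is matched if and only if the components
involving $R$ vanish.

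\begin{lemma}\label{lemmalimit}
As $N\to\infty$ with fixed parity, $\Phi_m$ converges uniformly on $B$ to a
polynomial map $\Phi$. We have $\Phi(\xi_0)=0$, and $D\Phi(\xi_0)$ is
invertible.
\end{lemma}

{\em Proof. }Put $s_+=1+\alpha$, $s_-=\gamma-\alpha$ and
$Q=\kappa-\frac12(1+\gamma)$. We claim that the components of $\Phi$ are, in
the above order,
\begin{equation}\label{eqPhi}
\begin{gathered}
Q-\lambda s_\pm,\qquad\sigma\pm\tfrac12s_\mp\mp\lambda\beta,\qquad
s_\pm\big(\beta-Q+\lambda(\pm\alpha-\gamma_\pm)\big),\\
\beta(\beta-Q)+\alpha\big(\sigma-\alpha+\tfrac12(\gamma-1)\big)
-y\beta(1+\gamma),\\
\tfrac12(\kappa-\sigma)-\lambda c,\qquad
2c\,(1+\gamma-\kappa-\sigma-2\lambda d).
\end{gathered}
\end{equation}
Note that $mT=O(\log m)$. For $p\in P_\pm$ and $x=|t\mp T|$ we have
$G_p=\frac x2-\sum_{n\geq1}\frac1ne^{-nx}\cos n(\theta-\theta_p)$. Summing over
the row gives
\begin{equation}\label{eqrow}
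\begin{split}
\frac2{m\eps}\sum_{p\in P_\pm}\ell_pG_p={}&a_\pm x-\gamma_\pm e^{-x}\\
&-\sum_{n=m,2m,\ldots}\Big(\frac{2a_\pm}n+\frac{\gamma_\pm e^{-x}}{n+1}
+\frac{\gamma_\pm e^x}{n-1}\Big)e^{-nx}\cos n(\theta-\theta_{p_\pm}).
\end{split}
\end{equation}

For a function $\psi$ on the cylinder let
$j\psi=(\psi,\partial_t\psi,\Delta\psi)$, evaluated at $p=p_\pm$. We first
compute $j(v-\ell_pG_p)$. The other points of the same row contribute
$\eps(a_\pm A_0+\gamma_\pm A_1)$, where
$$
A_0=\sum_{q\in P_\pm\setminus\{p\}}G_q,\qquad
A_1=\sum_{q\in P_\pm\setminus\{p\}}\cos(\theta-\theta_q)\,G_q.
$$
Both are even in $t-t_p$. The function $A_0$ is harmonic near $p$ with
$A_0(p)=\log m$, hence $j(a_\pm A_0)=O(\log m)$. Further
\begin{align*}
A_1(p)&=\sum_{i=1}^{m-1}\cos\frac{2\pi i}m\,\log\Big(2\sin\frac{\pi i}m\Big)
=-\frac m2+o(m),\\
\Delta A_1(p)&=-A_1(p)-\sum_{i=1}^{m-1}\Big(1+\cos\frac{2\pi i}m\Big)
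=-\frac m2+o(m),
\end{align*}
where the first sum is a Riemann sum. For the opposite row we use
(\ref{eqrow}) at $x=2T$. The $n$-th term of the series is a combination of the
functions $e^{-(n\pm1)x}\cos n\theta$ with coefficients $O(1/n)$. Applying
$\partial_t$ or $\Delta$ multiplies these by $O(n)$. By (\ref{eqscales}) the
whole series contributes only $O(\eps)$, and so does $\ell_oG_o$. The first
line of (\ref{eqrow}) contributes
$\frac{m\eps}2(-\gamma_\mp,\pm s_\mp,-2\beta-\gamma_\mp)+o(m\eps)$. Altogether
$$
\frac{j(v-\ell_pG_p)}{m\eps}\to\big(Q,\ \sigma\pm\tfrac12s_\mp,\ Q-\beta\big),
\qquad\frac{j\ell_p}\eps\to(s_\pm,\ \pm\beta,\ \pm\alpha-\gamma_\pm).
$$
Since $\log(2/\ell_p(p))=\lambda m+O(1)$, we have
$jR_p=j(v-\ell_pG_p)-\lambda m\,j\ell_p+O(\eps)$. This gives the first line of
(\ref{eqPhi}).

Near $o$ we have $\ell_o=\eps(c-d|z|^2)$ in the chart $z$. By (\ref{eqrow}) the
function $u-\ell_o\log|z|$ equals
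$$
\frac{m\eps}2\Big((\kappa-\sigma+o(1))+(\kappa+\sigma-1-\gamma+o(1))|z|^2\Big),
$$
up to terms which vanish to order $m$ at $o$. The last line of (\ref{eqPhi})
follows as before.

To compute $\cF_0$ we write $v=\sum v_n(t)\cos n\theta$ for $|t|<T$. In the
chart $z$ we have $\varphi=-e^tv_t$ and
$\Delta u=e^{-t}(v_{tt}+2v_t+v+v_{\theta\theta})$. Then (\ref{eqflux}) becomes
$$
\cF_0=\pi\cH_0+\frac\pi2\sum_{n>0}\cH_n,\quad
\cH_n=(v_n'')^2-2v_n'v_n'''+2(n^2+1)(v_n')^2-(n^2-1)^2v_n^2,
$$
evaluated at $t=0$. By (\ref{eqrow}), the derivatives of $v_0/(m\eps)$ at $t=0$
converge to those of
$$
\kappa\cosh t+\sigma\sinh t-t(\alpha\cosh t+\beta\sinh t)
-\tfrac12(e^t+\gamma e^{-t}).
$$
This yields
$\cH_0/(4m^2\eps^2)\to\beta(\beta-Q)+\alpha(\sigma-\alpha+\frac12(\gamma-1))$.
The only other modes are $n=m,2m,\ldots$, for which
$v_n=\sum_\pm\big(B_\pm e^{(n\pm1)t}+C_\pm e^{-(n\pm1)t}\big)$ with
\begin{align*}
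(n\pm1)B_\pm&=-\tfrac12m\eps\,e^{-nT}(s_+\pm\beta+o(1)),\\
(n\pm1)C_\pm&=-\tfrac12m\eps\,e^{-nT}(-1)^{n/m}(s_-\pm\beta+o(1)),
\end{align*}
uniformly in $n$. Inserting this we get
\begin{align*}
\cH_n&=16n\big((n+1)^2B_+C_+-(n-1)^2B_-C_-\big)\\
&=8nm^2\eps^2\,(-y/m)^{n/m}\big(\beta(1+\gamma)+o(1)\big).
\end{align*}
Only $n=m$ survives in the limit, and (\ref{eqPhi}) is proved.

Substitution shows that $\Phi(\xi_0)=0$. Now let $D\Phi(\xi_0)\dot\xi=0$.
Taking differences in the first and in the third pair of components gives
$2\dot\alpha=\dot\gamma$ and $2\dot\alpha=-\dot\gamma$, hence
$\dot\alpha=\dot\gamma=0$. The sum of the second pair gives $\dot\sigma=0$. The
three pairs then reduce to $\dot\kappa=\dot\lambda$,
$\dot\beta=-2\dot\lambda$ and $\dot\beta=\dot\kappa+\dot\lambda$, so these
variables vanish. The remaining components give $\dot y=\dot c=\dot d=0$.
\kasten

\section{Doubling by reflection}\label{secdouble}

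In this section and the next, $\xi\in B$ is matched and $m$ is large. We write
$\cO(\eps^s)$ for a quantity bounded by $Cm^C\eps^s$. Here $C$ is independent
of $m$ and $\xi$, but may depend on the number of derivatives involved. In
particular $\cO(1)$ allows polynomial growth in $m$. Since
$\eps\leq e^{-m/4}$, we have $\cO(\eps^s)\to0$ for every $s>0$.

Put $\delta=m^{-2}$. Near $p\in P$ we use the chart $w_p$, with $r=|w_p|$ and
$\tau=\tau_p$. As $b$ is bounded, the metric of $\Sp^3$ near the origin of this
chart is $e^{2\omega}$ times the Euclidean metric, with uniform bounds for
$\omega$ and its derivatives. Moreover $\omega$ is even in the vertical
coordinate. The disks $\{r\leq4\delta\}$ are disjoint and do not meet
$\{|z|=1\}$. All derivatives of $u$ are $\cO(\eps)$ outside the disks
$\{r<\delta/4\}$, and all derivatives of $\tilde R$ are $\cO(\eps)$ on
$\{r\leq4\delta\}$. Hence (\ref{eqexpansion}) implies
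\begin{equation}\label{eqmatch}
\big|D^j\big(u-\tau\arcosh\tfrac r\tau\big)\big|
=\cO(\eps)\,r^{2-j}+\cO(\eps^3)\,r^{-2-j}
\quad\mbox{for }2\tau\leq r\leq4\delta.
\end{equation}

Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and
$\chi=0$ on $[2,\infty)$, and let $\chi_\eps=\chi(r/\sqrt\eps)$. We define a
surface $M^+$ as follows. Over $\{\tau\leq r\leq2\delta\}$ it is the vertical
graph, in the chart $w_p$, of
$$
\bar u=\chi_\eps\,\tau\arcosh\frac r\tau+(1-\chi_\eps)\,u.
$$
Outside the disks $\{r<3\delta\}$ it is the round graph
$x\mapsto(x\cos u,\sin u)$, with $u$ taken in the round metric. Over
$\{2\delta\leq r\leq3\delta\}$ the round graph is the vertical graph of
$u+\cO(\eps^2)$, and we interpolate between this function and $u$ by a radial
cutoff.

Thus $M^+$ has genus zero and meets $\Sp^2$ orthogonally along its $N$ boundary
circles. Near these it coincides with half catenoids, so reflection at $\Sp^2$
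extends it to a smooth immersion $f:M\to\Sp^3$ of a closed surface of genus
$N-1$. We choose $\nu$ to point upward on $M^+$. Both $f$ and $\nu$ are
equivariant under the group $\Gamma$ generated by the reflections at $\Sp^2$
and at the great spheres $\theta\in\frac\pi m{\mathbb Z}$.

Let $\rho=\delta\rho_0(r/\delta)$, where $\rho_0$ is smooth and nondecreasing
with $\rho_0(x)=x$ for $x\leq1$ and $\rho_0(x)=2$ for $x\geq3$. Away from the
necks we put $\rho=2\delta$. On balls of radius comparable to $\rho$, the
rescaled surface is smoothly close to a piece of a catenoid or of a plane.
Therefore $\hat g=\rho^{-2}g$ has uniformly bounded geometry, and $h/\rho$ is
uniformly bounded in every $C^k(\hat g)$. The area of $\hat g$ is $\cO(1)$,
because each neck is a cylinder of length $O(m)$.

\begin{lemma}\label{lemmaapprox}
We have $\rho H=\cO(\eps)$ uniformly, and $\rho^3W(f)=\cO(\eps^{3/2})$ in every
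$C^k(\hat g)$. Furthermore
\begin{equation}\label{eqapproxenergy}
\cW(f)=8\pi+\sum_{p\in P}\Big(\frac12\cF_p-\pi\langle\ell_p,\ell_p\rangle\Big)
+\cO(\eps^3).
\end{equation}
\end{lemma}

{\em Proof. }Outside the disks $\{r<2\delta\}$ the surface is a round graph of
$u+\cO(\eps^2)$. There $H=\cO(\eps)$ and
$W(f)=\Delta(\Delta+2)u+\cO(\eps^2)=\cO(\eps^2)$. Inside the disks we denote
Euclidean quantities by an index $e$. We have $W=e^{-3\omega}W_e$ and
$H=e^{-\omega}(H_e-2\partial_\nu\omega)$, and $\partial_\nu\omega=\cO(\eps)/r$
because $\omega$ is even. For $r\leq\sqrt\eps$ we have $H_e=W_e=0$. For
$r\geq\sqrt\eps$ we have $r^{j-1}|D^j\bar u|=\cO(\eps)/r$ for $j\geq1$. The
operators $H_e$ and $W_e$ are odd in the graph function, hence
$$
H_e=\Delta\bar u+\cO(\eps^3)r^{-4},\qquad
W_e=\Delta^2\bar u+\cO(\eps^3)r^{-6},
$$
with corresponding bounds for the derivatives. On
$\{\sqrt\eps\leq r\leq2\sqrt\eps\}$ we get
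$r^j|D^j(\bar u-u)|=\cO(\eps^2)$ from (\ref{eqmatch}), and $\bar u=u$ further
out. As $\Delta u=\cO(\eps)$ and $\Delta^2u=0$ in this region, the first two
claims follow.

Let $U_p=\{r<\delta\}$, and let $M_p$ be the neck of $M$ over $U_p$. Using also
$\Delta u=\cO(\eps)(1+|\log r|)$ on $U_p$, the same estimates show
\begin{equation}\label{eqneckenergy}
\int_{M_p}H_e^2\,d\mu_e=2\int_{U_p}(\Delta u)^2+\cO(\eps^3).
\end{equation}
Now put $\tilde u=(1-\chi(4r/\delta))u$. Replacing the part of $M^+$ over each
$U_p$ by the vertical graph of $\tilde u$ yields a sphere $\tilde M$, which is
a round graph of $\tilde u+\cO(\eps^2)$. Taylor expansion at $\Sp^2$ gives
$$
\cW(\tilde M)=4\pi+\frac14\int_{\Sp^2}\tilde u\,\Delta(\Delta+2)\tilde u
+\cO(\eps^3)=4\pi+\frac14\sum_p\int_{U_p}\tilde u\,\Delta^2\tilde u+\cO(\eps^3).
$$
We compare $\cW(f)$ with $2\cW(\tilde M)$, using the second expression in
(\ref{eqenergy}) and Gau{\ss}-Bonnet in the charts $w_p$. The topological terms
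and the boundary terms cancel. Thus the difference is the sum over $p$ of the
integral of $\frac14H_e^2$ over $M_p$, minus twice that over the graph of
$\tilde u|_{U_p}$. With (\ref{eqneckenergy}) we obtain
$$
\cW(f)=8\pi+\frac12\sum_p\int_{U_p}
\big(\tilde u\,\Delta^2\tilde u-(\Delta\tilde u)^2+(\Delta u)^2\big)+\cO(\eps^3).
$$
By Green's formula the first two terms integrate to $J(\delta)$, and the third
to $\lim_{r\to0}J(r)-J(\delta)$. Now (\ref{eqapproxenergy}) follows from
(\ref{eqJ}). \kasten

\section{Nondegeneracy of the second variation}\label{secnondeg}

For a function $\phi$ on $M$ let $f_\phi=f\cos\phi+\nu\sin\phi$, and define
$\cE(\phi)$ by
$$
\frac d{dt}\cW(f_{\phi+t\psi})\Big|_{t=0}=\int_M\cE(\phi)\,\psi\,d\mu_g.
$$
Then $\cE(0)=\frac12W(f)$. The linearization $\cP=D\cE(0)$ is a selfadjoint
elliptic operator of order four which commutes with $\Gamma$. We use the norm
$\|\psi\|_*=\|\psi/\rho\|_{W^{2,2}(\hat g)}$. Its square is uniformly
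equivalent to
$$
\int_M\big(|\nabla^2\psi|^2+\rho^{-2}|\nabla\psi|^2+\rho^{-4}\psi^2\big)\,d\mu_g.
$$

The catenoid at $p$ is parametrized by $\tau(e^{i\vartheta}\cosh s,s)$ in the
chart $w_p$. Fix a smooth even function $\zeta(s)\geq0$, not identically zero,
with support in $[-1,1]$. Let $Z$ be the space of functions on $M$ which are
supported in the cores $\{|s|\leq1\}$ of the necks, and whose product with
$d\mu_g$ has on each core the form
\begin{equation}\label{eqZ}
\zeta(s)(\mu_0+\mu_1\cos\vartheta+\mu_2\sin\vartheta)\,ds\,d\vartheta,
\qquad\mu_i\in\R.
\end{equation}
Let $X$ be the space of $\Gamma$-invariant functions in $W^{2,2}(M)$ which are
orthogonal to $Z$ in $L^2(\mu_g)$.

\begin{lemma}\label{lemmacoercive}
For all $\psi\in X$ we have
$\|\psi\|_*^2\leq\cO(1)\int_M\psi\,\cP\psi\,d\mu_g$.
\end{lemma}

{\em Proof. }Put $L=\Delta_g+|h^\circ|^2$ and $q=L\psi$. We differentiate
$\int(1+\frac14H^2)\,d\mu_g$ twice along $f_{t\psi}$, using
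$\dot H=\Delta_g\psi+(|h|^2+2)\psi$. The terms without a factor $H$ are those
of Weiner's formula for minimal surfaces \cite{Wei78}. For the others we note
that
$$
|\ddot H|\leq C\rho^{-1}\big(|\psi|/\rho+|\nabla\psi|+\rho|\nabla^2\psi|\big)^2,
$$
so that they are bounded by $C\sup|\rho H|\,\|\psi\|_*^2$. By Lemma
\ref{lemmaapprox} we get
\begin{equation}\label{eqsecond}
\int_M\psi\,\cP\psi\,d\mu_g=\frac12\int_Mq(q+2\psi)\,d\mu_g+\cO(\eps)\|\psi\|_*^2.
\end{equation}

We first show that
\begin{equation}\label{eqstep1}
\|\psi\|_*\leq\cO(1)\big(\|q\|_{L^2}+\|\psi\|_{L^2}\big).
\end{equation}
On the complement of the necks $M_p$ this is the interior $L^2$ estimate at
scale $\delta$. Over $\{r\leq2\delta\}$ we identify $M$ with the catenoid by
vertical projection on each sheet. We have $e^{2\omega}L=L_e$ by conformal
covariance. Let $L_0$ be the corresponding operator of the catenoid. By
(\ref{eqmatch}) the coefficients of $r^2(L_e-L_0)$ in the coordinates
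$(s,\vartheta)$ are $\cO(\eps)$. We apply Lemma \ref{lemmacatenoid} to
$\chi(r/\delta)\psi$, with $S=O(m)$. The commutator with the cutoff is
supported where the estimate is already known. Summing over $p$ and absorbing
the term $\cO(\eps)\|\psi\|_*$ proves (\ref{eqstep1}).

Next we compare with the round sphere. The part of $M^+$ outside
$\{r<\sqrt\eps\}$ is a round graph. There $\rho|h|=\cO(\eps^{1/2})$, and $g$
agrees with the round metric up to $\cO(\eps^{1/2})$ in the scale invariant
$C^1$ norm. We regard $\tilde\psi=(1-\chi_\eps)\psi$ as a function on $\Sp^2$,
which vanishes near $P$. Then
$$
\Delta\tilde\psi=(1-\chi_\eps)q+e_1+e_2,\qquad
\|e_1\|_{L^2}=\cO(\eps^{1/2})\|\psi\|_*,\quad\|e_2\|_{L^2}\leq C\|\psi\|_*,
$$
where the commutator $e_2$ is supported in a set of area $\cO(\eps)$. Hence
$$
\|e_1+e_2\|_{L^{4/3}}=\cO(\eps^{1/4})\|\psi\|_*.
$$
Let $\psi'$ be the solution of $\Delta\psi'=(1-\chi_\eps)q-{\rm const}$ with
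the same mean value as $\tilde\psi$. As $W^{2,4/3}(\Sp^2)$ embeds into $C^0$,
we have
\begin{equation}\label{eqclose}
\|\psi'-\tilde\psi\|_{C^0}+|{\rm const}|=\cO(\eps^{1/4})\|\psi\|_*.
\end{equation}
The $L^2$ norm of $\psi$ over $\{r\leq2\sqrt\eps\}$ is at most
$C\eps\|\psi\|_*$, and $\|q\|_{L^2}\leq C\|\psi\|_*$. Therefore
\begin{equation}\label{eqsplit}
\begin{split}
\int_{M^+}q(q+2\psi)\,d\mu_g={}&\int_{M^+}\big(1-(1-\chi_\eps)^2\big)q^2\,d\mu_g\\
&+\int_{\Sp^2}\Delta\psi'\,(\Delta+2)\psi'+\cO(\eps^{1/4})\|\psi\|_*^2.
\end{split}
\end{equation}
By symmetry $\psi'=c_0+c_1x_3+\psi''$, where $\psi''$ consists of spherical
harmonics of degree at least two. The last integral is thus at least
$\frac23\|\Delta\psi''\|_{L^2}^2$. Now $\tilde\psi(p_\pm)=0$ and
$x_3(p_\pm)=\pm\tanh T$, where $T\geq1/m$. By (\ref{eqclose}) this implies
$$
|c_0|+|c_1|\leq Cm\|\Delta\psi''\|_{L^2}+\cO(\eps^{1/4})\|\psi\|_*.
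$$
Inserting this in (\ref{eqsplit}), and using that $\psi$ is even, we get
$$
\|q\|_{L^2}^2+\|\psi\|_{L^2}^2\leq\cO(1)\int_Mq(q+2\psi)\,d\mu_g
+\cO(\eps^{1/4})\|\psi\|_*^2.
$$
The lemma follows from (\ref{eqsecond}) and (\ref{eqstep1}) by absorption.
\kasten

\begin{proposition}\label{propreduction}
There is a smooth function $\phi\in X$, depending continuously on the matched
parameter $\xi$, such that
$$
\cE(\phi)\in Z,\qquad\|\phi/\rho\|_{C^{4,1/2}(\hat g)}=\cO(\eps^{3/2}),\qquad
\cW(f_\phi)=\cW(f)+\cO(\eps^3).
$$
\end{proposition}

{\em Proof. }Let $q\in C^{0,1/2}(M)$ be $\Gamma$-invariant. By Lemma
\ref{lemmacoercive} and Lax-Milgram there is a unique $\psi\in X$ such that the
functional $\cP\psi-q$ vanishes on $X$, and
$\|\psi\|_*\leq\cO(1)\|\rho^3q\|_{C^0}$. So far this is the weak form of a free
boundary problem on a fundamental domain of $\Gamma$. We extend it by a
parity argument similar to that of \cite{KL21}. The functional is invariant, hence it vanishes
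on all functions which are odd under a reflection in $\Gamma$. Any test
function differs from its $\Gamma$-average by a sum of such odd functions. If
it is orthogonal to $Z$, then its average belongs to $X$. It follows that
$\cP\psi-q\in Z$ weakly on the closed surface $M$.

Testing with $\rho\zeta$, $\rho\zeta\cos\vartheta$ and $\rho\zeta\sin\vartheta$
on each core shows that $\rho^3(\cP\psi-q)$ is bounded in every $C^k(\hat g)$
by $\cO(1)\|\rho^3q\|_{C^0}$. The operator $\rho^3\cP\rho$ is uniformly
elliptic on $(M,\hat g)$ with uniformly smooth coefficients. Interior Schauder
estimates now give, for $\psi=:{\mathcal G}q$,
$$
\|\psi/\rho\|_{C^{4,1/2}(\hat g)}\leq\cO(1)\|\rho^3q\|_{C^{0,1/2}(\hat g)}.
$$

Write $\cE(\phi)=\cE(0)+\cP\phi+{\mathcal N}(\phi)$. The expression
$\rho^3\cE(\phi)$ is a smooth function of $\phi/\rho$ and its first four
derivatives with respect to $\hat g$, with uniform bounds. Thus on the ball
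$\|\phi/\rho\|_{C^{4,1/2}}\leq\eps$ the map $\phi\mapsto\rho^3{\mathcal N}(\phi)$
into $C^{0,1/2}$ has Lipschitz constant $C\eps$. By Lemma \ref{lemmaapprox},
$$
\phi\mapsto-{\mathcal G}\big(\cE(0)+{\mathcal N}(\phi)\big)
$$
is a contraction of this ball in $X$, and its fixed point has norm
$\cO(\eps^{3/2})$. The fixed point is smooth by elliptic regularity. For fixed
$m$ the immersion $f$ and the space $Z$ depend continuously on $\xi$, and so
does $\phi$ by uniqueness and compactness. Finally
$\rho^3\cE(t\phi)=\cO(\eps^{3/2})$ for $t\in[0,1]$, and integration in $t$
yields the estimate for the energy. \kasten

\section{Critical points which are not minimal}\label{secproof}

Let $K_p$ and $K_0$ be the conformal vector fields on $\Sp^3$ which generate
the dilations of the charts $w_p$ and $z$. Let $M_0$ be the part of $M$
corresponding to $\{|z|\leq1\}$. We consider the integrals
$$
I_p=\int_{M_p}W(f_\phi)\langle K_p,\nu_\phi\rangle\,d\mu_\phi,\qquad
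I_0=\int_{M_0}W(f_\phi)\langle K_0,\nu_\phi\rangle\,d\mu_\phi,
$$
where $\nu_\phi$ and $\mu_\phi$ are the normal and the area measure of
$f_\phi$. The integrands are conformally invariant and are supported in the
cores.

\begin{lemma}\label{lemmaflux}
We have $I_p=2\cF_p+\cO(\eps^{5/2})$ and $I_0=2\cF_0+\cO(\eps^{5/2})$. If $I_0$
and all $I_p$ vanish, then $f_\phi$ is a Willmore immersion.
\end{lemma}

{\em Proof. }We apply (\ref{eqnoether}) in the chart $w_p$, respectively $z$.
Near $\{r=\delta\}$, respectively $\{|z|=1\}$, the two sheets of $f_\phi$ are
the vertical graphs of $\pm(u+\cO(\eps^{3/2}))$, with the error measured in
$C^3$. They contribute equally to the boundary integral. Since $u=\cO(\eps)$
there, the first claim follows from (\ref{eqflux}) and Lemma \ref{lemmalocal}.

On the core at $p$, the measure $W(f_\phi)\,d\mu_\phi$ is $2+o(1)$ times a
measure of the form (\ref{eqZ}). For $p\in P_\pm$ we let $\vartheta=0$ be the
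direction of $K_0(p)$, so that $\mu_2=0$ by symmetry. For $p=o$ we have
$\mu_1=\mu_2=0$. Up to positive constant factors, we have on the core
$$
\langle K_p,\nu_\phi\rangle=s\tanh s-1+o(1),\qquad
\langle K_0,\nu_\phi\rangle=-\frac{\cos\vartheta}{\cosh s}+o(1),
$$
the latter for $p\in P_\pm$. Note that $s\tanh s<1$ for $|s|\leq1$. Hence
$I_o=0$ implies that $W(f_\phi)$ vanishes on $M_o$. For $p\in P_\pm$ let $I_p'$
be the integral of $W(f_\phi)\langle K_0,\nu_\phi\rangle$ over $M_p$. After
normalization, the linear map $(\mu_0,\mu_1)\mapsto(I_p,I_p')$ is close to the
identity, so it suffices to show $I'_{p_\pm}=0$. We have $mI'_{p_-}=I_0=0$. By
M\"obius invariance the integral of $W(f_\phi)\langle K_0,\nu_\phi\rangle$ over
all of $M$ is zero, and this gives $I'_{p_+}=0$. \kasten

We can now prove the theorem from the introduction, in a more precise form.

\begin{theorem}\label{thm1}
For all large $N$ there are matched parameters $\xi_N$, with $\xi_N\to\xi_0$,
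such that $f_\phi$ is a Willmore embedding of genus $N-1$ and
\begin{equation}\label{eqfinal}
\cW(f_\phi)=8\pi-(4\pi+o(1))\,m\,e^{-2\lambda m},\qquad\lambda\to\tfrac12.
\end{equation}
No open subset of this surface is conformally minimal. In the chart $z$, its
upper half has genus zero and meets the horizontal plane orthogonally along $N$
curves, on which $\partial_\eta H=0$.
\end{theorem}

{\em Proof. }We fix the parity of $N$. Let $A_m\subset B$ be the closed set of
matched parameters. On $A_m$ we define $\Psi_m$ in the same way as $\Phi_m$,
but with $\cF_p$ and $\cF_0$ replaced by $\frac12I_p$ and $\frac12I_0$. The
difference $\Psi_m-\Phi_m$ is continuous on $A_m$, it is $\cO(\eps^{1/2})$ by
Lemma \ref{lemmaflux}, and its components involving $R$ are zero. By Tietze's
theorem we extend it continuously to $B$, keeping these components zero and
keeping the supremum of the others. If $A_m$ were empty we would take the zero
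function. Then $\Psi_m\to\Phi$ uniformly on $B$. By Lemma \ref{lemmalimit} and
the Brouwer degree, $\Psi_m$ has zeros $\xi_N$ converging to $\xi_0$. As the
components involving $R$ vanish, $\xi_N$ belongs to $A_m$. The remaining
components say that $I_0$ and all $I_p$ vanish. Hence $f_\phi$ is a Willmore
immersion by Lemma \ref{lemmaflux}.

The same lemma gives $\cF_p=\cO(\eps^{5/2})$. We have
$\langle\ell_p,\ell_p\rangle=(2+o(1))\eps^2$ at the $2m$ points of $P_\pm$, and
$\langle\ell_o,\ell_o\rangle=O(\eps^2)$. Thus (\ref{eqfinal}) follows from
(\ref{eqapproxenergy}) and Proposition \ref{propreduction}. In particular
$\cW(f_\phi)<8\pi$, so $f_\phi$ is an embedding by the Li-Yau inequality
\cite{LY82}. Being embedded and symmetric, the surface meets $\Sp^2$ only along
$\partial M^+$. The statement about the upper half follows, since $H$ is even.

It remains to exclude conformal minimality. We write $\R^{4,1}=\R e_0\oplus\R^4$
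and use the conformal Gau{\ss} map
$$
Y=\tfrac12H(e_0+f_\phi)+\nu_\phi:M\to\R^{4,1},
$$
see \cite{Bry84}. It transforms linearly under M\"obius maps. The mean
curvature in any space form is a multiple of $\langle Y,a\rangle$ for a
suitable constant vector $a\neq0$. If an open subset were conformally minimal,
then $\langle Y,a\rangle$ would vanish there, and hence on all of $M$ because
Willmore surfaces are real analytic. So it suffices to show that the span $V$
of $Y(M)$ is $\R^{4,1}$.

The space $V$ is $\Gamma$-invariant. It therefore contains its projections to
the three isotypic components
$$
{\rm span}(e_0,e_3),\qquad\R e_4,\qquad{\rm span}(e_1,e_2),
$$
of which the last is irreducible. By (\ref{eqv}), (\ref{eqrow}) and
$\xi_N\to\xi_0$, we have near $t=\pm2$ in the round metric
$$
u=m\eps\big(\tfrac12\pm x_3+o(1)\big)\quad\mbox{in }C^2.
$$
The upper sheet there is a round graph of $u+\cO(\eps^{3/2})$. Its mean
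curvature is $(\Delta+2)u$ and its normal is $e_4-\nabla u-ux$, up to errors
$\cO(\eps^{3/2})$. This gives
$$
Y=e_4+m\eps\big(\tfrac12e_0\mp e_3+o(1)\big)\quad\mbox{near }t=\pm2.
$$
Hence $V$ contains $e_4$, $e_0$ and $e_3$. Finally consider the neck at
$(t,\theta)=(T,0)$. On its waist $H=\cO(1)$ and $x_2=O(\eps)$, and there is a
point where $\nu_\phi=e_2+o(1)$. At this point the $e_2$-component of $Y$ is
nonzero. We conclude that $V=\R^{4,1}$. \kasten

\section{Appendix: An estimate on the catenoid}

On the catenoid $C_\tau$, parametrized by $\tau(e^{i\vartheta}\cosh s,s)$, we
have $r=\tau\cosh s$ and
$$
L_0=r^{-2}\big(\partial_s^2+\partial_\vartheta^2+2\cosh^{-2}s\big).
$$

\begin{lemma}\label{lemmacatenoid}
Let $\psi\in W^{2,2}(C_\tau)$ be even in $s$ and supported in $\{|s|\leq S\}$,
where $S\geq1$. Assume that $\psi$ has integral zero against all measures
(\ref{eqZ}). Then
$$
\|\psi/r\|_{W^{2,2}(\R\times\Sp^1)}\leq CS^2\,\|L_0\psi\|_{L^2(C_\tau)},
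$$
where $C$ depends only on $\zeta$.
\end{lemma}

{\em Proof. }By scaling we may assume $\tau=1$. Put $v=\psi/\cosh s$ and
$q=\cosh s\,L_0\psi$, so that
$\|q\|_{L^2(\R\times\Sp^1)}=\|L_0\psi\|_{L^2(C_1)}$ and
\begin{equation}\label{eqcyl}
v_{ss}+v_{\vartheta\vartheta}+2\tanh s\,v_s+(1+2\cosh^{-2}s)\,v=q.
\end{equation}
By the elliptic estimate for (\ref{eqcyl}) it suffices to bound $v$ in $L^2$.
We expand in Fourier modes with respect to $\vartheta$. For $|n|\geq2$,
multiplying by $v_n$ and integrating gives
$$
\int_\R\big(|v_n'|^2+(n^2-1-\cosh^{-2}s)|v_n|^2\big)\,ds
\leq\|q_n\|_{L^2}\|v_n\|_{L^2},
$$
and hence $\|v_n\|_{L^2}\leq\frac12\|q_n\|_{L^2}$. For $|n|\leq1$ we use the
equation
$$
\psi_n''+(2\cosh^{-2}s-n^2)\psi_n=q_n\cosh s.
$$
The homogeneous equation has the following solutions with Wronskian one:
\begin{align*}
&y_1=1-s\tanh s,&&y_2=\tanh s&&\mbox{for }n=0,\\
&y_1=1/\cosh s,&&y_2=\tfrac12(\sinh s+s/\cosh s)&&\mbox{for }|n|=1.
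\end{align*}
Since $\psi_n'(0)=0$, we have for $0\leq s\leq S$
$$
\psi_n(s)=\psi_n(0)\,y_1(s)+\int_0^s
\big(y_2(s)y_1(s')-y_1(s)y_2(s')\big)\,q_n(s')\cosh s'\,ds'.
$$
In both cases the kernel, multiplied by $\cosh s'/\cosh s$, is bounded by
$C(1+s)$. The integral term therefore contributes at most
$CS^2\|q_n\|_{L^2}$ to $\|v_n\|_{L^2}$. Finally $\int\zeta\psi_n\,ds=0$ and
$\int\zeta y_1\,ds>0$, which implies $|\psi_n(0)|\leq C\|q_n\|_{L^2}$. As
$y_1/\cosh s$ belongs to $L^2(\R)$, the lemma follows. \kasten

\end{document}
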